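\documentclass[12pt,a4paper,reqno]{article}

\usepackage{indentfirst}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lemma}[teo]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[teo]{Remark}
\numberwithin{equation}{section}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\loc}{\mathrm{loc}}

\title{Limit shape and sharp phase transition for the spread of infection among biased random walks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
An infection spreads by contact, without recovery, in a Poisson cloud of independent biased random walks on $\Z^d$. Baldasso and Stauffer proved that it is swept away by the bias at small densities and advances against the bias at large densities. They asked whether a single critical density separates the two behaviors. We prove that it does, in every dimension. At every density the infected region has a limit shape, with a polynomial error bound, and this shape grows continuously and strictly with the density. We find the order of the large deviation probabilities of the front on both sides of its speed, and we show that in dimension one the infection survives locally at the critical density. The main tools are a martingale concentration bound and a differential inequality in the density.
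\end{abstract}

\section{Introduction}

Let $p(\cdot)$ be a probability distribution on the $2d$ unit vectors of $\Z^d$, $d\ge1$, that gives positive mass to each of them, and let $v=\sum_f p(f)f$ be its drift. Start with an independent Poisson number of particles of mean $\rho>0$ on each site, and let the particles perform independent rate-one random walks with jump distribution $p(\cdot)$. One more particle, which is infected, is put at the origin at time zero. A particle that shares a site with an infected one becomes infected at once and never recovers. Write $\xi_t(x)$ for the number of infected particles at $x$ at time $t$, and
\[
r_t=\max\{x\cdot e_1:\xi_t(x)>0\}
\]
for the front in the first coordinate direction.

Baldasso and Stauffer~\cite{bs} studied this process when $v_1<0$. They showed that, for each $\delta>0$ and small enough $\rho$, the probability that $r_t\ge(v_1+\delta)t$ is exponentially small. For large enough $\rho$ they showed that $r_t\ge ct$ except with probability $\exp\{-c(\log t)^{1+\Delta}\}$, for some $c,\Delta>0$. They left open whether one critical density separates the two regimes. Our first theorem answers this question.

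\begin{teo}\label{t:speed}
There is a continuous and strictly increasing function $s:(0,\infty)\to(v_1,\infty)$, with $s(0+)=v_1$ and $s(\infty)=\infty$, such that, for every $\rho>0$,
\[
\lim_{t\to\infty}\frac{r_t}{t}=s(\rho)\qquad\P_\rho\text{-almost surely.}
\]
In particular, if $v_1<0$, there is a unique $\rho_c\in(0,\infty)$ such that the speed is negative for $\rho<\rho_c$, zero at $\rho_c$, and positive for $\rho>\rho_c$.
\end{teo}

The second theorem extends both estimates of~\cite{bs} to all densities and to all speeds up to the true one, with the optimal order of decay. Set
\[
\varphi(t)=\sqrt t\ \text{ if }d=1,\qquad \varphi(t)=t/\log t\ \text{ if }d=2,\qquad \varphi(t)=t\ \text{ if }d\ge3 .
\]

\begin{teo}\label{t:ld}
Let $\rho>0$ and $v_1<a<s(\rho)<a'$. There are $c,C>0$ such that, for all large $t$,
\[
e^{-Ct}\le\P_\rho[r_t\ge a't]\le e^{-ct}\qquad\text{and}\qquad e^{-C\varphi(t)}\le\P_\rho[r_t\le at]\le e^{-c\varphi(t)} .
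\]
\end{teo}

The speed is one coordinate of a limit shape.

\begin{teo}\label{t:shape}
There are compact convex sets $L_\rho\subset\R^d$, $\rho>0$, each containing the origin in its interior, with the following properties.
\begin{enumerate}[(i)]
\item For each $\rho$ there are $c,C>0$ such that, with probability at least $1-Ce^{-n^c}$, the following holds at all times $t\ge n$. Every infected particle lies in $vt+(t+t^{0.98})L_\rho$, and every particle in $vt+(t-t^{0.98})L_\rho$ is infected.
\item The map $\rho\mapsto L_\rho$ is continuous for the Hausdorff distance, and $L_\rho$ is contained in the interior of $L_{\rho'}$ whenever $\rho<\rho'$.
\item $L_\rho$ lies in the ball of radius $5\max\{\sqrt\rho,\rho\}$ about the origin. For some $c>0$ and all large $\rho$ it contains the ball of radius $c\rho$.
\end{enumerate}
Moreover, $s(\rho)=v_1+\max\{x\cdot e_1:x\in L_\rho\}$.
\end{teo}

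We say that the infection \emph{survives locally} if every site holds infected particles at arbitrarily large times, and that it \emph{dies out locally} if no site does.

\begin{teo}\label{t:local}
Assume $v\ne0$ and let $\rho_{\loc}=\inf\{\rho:-v\in L_\rho\}$. Then $0<\rho_{\loc}<\infty$. Almost surely, the infection dies out locally if $\rho<\rho_{\loc}$ and survives locally if $\rho>\rho_{\loc}$. If $d=1$, it also survives locally almost surely at $\rho=\rho_{\loc}$.
\end{teo}

\begin{remark}
If $v$ is a negative multiple of $e_1$, then $L_\rho$ is symmetric in the other coordinates, so $\rho_{\loc}=\rho_c$. We do not decide local survival at $\rho_{\loc}$ when $d\ge2$. The exponent $0.98$ has not been optimized.
\end{remark}

\bigskip

\textbf{Proof overview.} We work in the frame that moves with velocity $v$. In this frame a particle travels only about $\sqrt n$ by time $n$, so the particles ahead of the infection are almost unexplored.

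We first show, by a simple steering procedure, that the infection covers a ball of radius of order $t^{3/4}$ in time $t$. This beats the diffusive scale, which is enough to control the increments of the Doob martingale of the front. We obtain a limiting speed in each direction, with error $n^{0.95}$ at time $n$.

We then compare the effect of translating the whole state of the process with the effect of adding one particle. This shows that the derivative in $\rho$ of the expected front is at least of order $n^{0.98}$. Since this exceeds the error, the speed is strictly increasing. Linear growth in the moving frame is a consequence of this fact, rather than an input.

For the slowdown bound in Theorem~\ref{t:ld}, we alternate long runs at nearly full speed with short steering phases that take the infection out of the explored region.

\bigskip

\textbf{Related works.} For symmetric walks, Kesten and Sidoravicius proved linear growth~\cite{ks} and a shape theorem~\cite{ks2}, and B\'erard and Ram\'irez~\cite{br} proved a central limit theorem for the front in dimension one. Dauvergne and Sly~\cite{ds} obtained linear growth when healthy and infected particles jump at different rates. Versions with recovery are treated in~\cite{bs2,bho}. For biased walks we know of no result on the front beyond~\cite{bs}. Theorems~\ref{t:speed}--\ref{t:shape} allow $v=0$, and to our knowledge the error term, the strict monotonicity and the slowdown estimate are new in that case too.

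Several of the ideas used here come from earlier work. Counting genealogical paths, and gaining a drift from the better of two particles, go back to~\cite{ks}. The Poisson description of the unexplored particles is central in~\cite{ds}. Martingale concentration for growth models is due to Kesten~\cite{kesten}, and Armstrong and Cardaliaguet~\cite{ac} used it in place of subadditivity. Our differential inequality adapts Durrett's argument for the edge speed of the contact process~\cite{durrett}. Conchon-Kerjan, Kious and Rodriguez~\cite{ckr} proved strict monotonicity of the speed of a walk on a particle system by playing a finite-size gain against a finite-size error, and we follow that plan with different estimates. The passage from directional speeds to the shape is Blackwell's approachability argument~\cite{blackwell}. The traps of Section~\ref{s:local} resemble those of~\cite{bht}. The rate $\varphi$ is the known one for a walk that avoids moving traps~\cite{dgrs}.

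\section{Basic definitions}\label{s:basic}

Throughout, $X$ is a walk from the origin with jump distribution $p(\cdot)$, $u$ is a unit vector of $\R^d$, and $|\cdot|$ is the Euclidean norm. For any path $w$ we write $\bar w(t)=w(t)-vt$ and call this its \emph{centered position}. The constants $c,C>0$ may change from line to line. Standard facts about $X$ are collected in Lemma~\ref{l:rw}.

Let $Q$ be the sum over $x\in\Z^d$ of the laws of $x+X$. For every $(x,t)$ we have $Q[w(t)=x]=1$. Given $w(t)=x$, the increments of $w$ after $t$ and its increments read backwards from $t$ are independent, and both are distributed as those of $X$. The trajectories that jump from $x-f$ to $x$ during $dt$ have mass $p(f)\,dt$, and they continue as $X$.

A \emph{cloud} of density $\rho$ is a Poisson process $\omega$ of trajectories with intensity $\rho Q$. Its law $\PP_\rho$ is invariant under translations of space and time. We use the Mecke formula~\cite[Chapter~4]{lp}: for $F\ge0$, and with a sum over distinct particles,
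\[
\EE_\rho\sum_{w_1,\dots,w_k\in\omega}F\big(w_1,\dots,w_k,\omega\setminus\{w_1,\dots,w_k\}\big)=\rho^k\int\EE_\rho F(w_1,\dots,w_k,\omega)\,dQ^k .
\]
We write $\P_\rho$ for the law of the cloud together with the initially infected particle $w_0$. By the Mecke formula, the configuration $\omega\cup\{w_0\}$ has density $N/\rho$ with respect to $\PP_\rho$, where $N$ is the number of particles at the origin at time zero. So, for any event $A$ defined by the configuration,
\begin{equation}\label{e:palm}
\P_\rho[A]\le(1+\rho^{-1})^{1/2}\,\PP_\rho[A]^{1/2},\qquad \PP_\rho[A,\,N\ge1]\le\rho\,\P_\rho[A].
\end{equation}

A \emph{chain} is a path that follows finitely many particles in succession, changing from one to the next at a time when they share a site. We say that $w$ \emph{infects} $w'$ during $[s,t]$ if some chain on $[s,t]$ begins on $w$ and ends on $w'$. Let $I_t$ be the set of particles that $w_0$ infects during $[0,t]$, and put
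\[
R_t=R_t(u)=\max_{w\in I_t}u\cdot\bar w(t),\qquad m_t=m_t(\rho,u)=\E_\rho R_t,\qquad \Lambda_t=\sup_{s\le t}\max_{w\in I_s}|\bar w(s)| .
\]
Thus $r_t=v_1t+R_t(e_1)$. Adding particles can only increase $R_t$. Also $m_t\ge0$, because $R_t\ge u\cdot\bar w_0(t)$.

\subsection{Genealogical chains}

For $\lambda\in[0,1]$, let $Z_t(\lambda)=\E_\rho\sum_{w\in I_t}e^{\lambda u\cdot\bar w(t)}$.

\begin{lemma}\label{l:first}
For all $t\ge0$, both $\E_\rho e^{\Lambda_t}$ and $\E_\rho\sum_{w\in I_t}e^{|\bar w(t)|}$ are at most $(1+\rho)e^{4(1+\rho)t}$. Furthermore, $Z_t(\lambda)\le(1+\rho)e^{(\lambda^2+4\rho)t}$.
\end{lemma}

\begin{proof}
Each particle of $I_t$ is infected within some finite subsystem. Trace back who infected whom in that subsystem. This gives a chain $\gamma$ through distinct particles $w_0,w_1,\dots,w_k$, with changes at times $0\le t_1<\dots<t_k\le t$, such that at each $t_i>0$ one of $w_{i-1},w_i$ jumps onto the other.

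We sum over all such chains and integrate $w_1,\dots,w_k$ against $\rho Q$ by the Mecke formula. A change at time zero, or at a jump of the current particle, has weight $\rho$. A change caused by the arrival of the new particle has weight $\rho\,dt$. After each change the chain continues as an independent walk. Hence, if $J$ denotes the number of jumps during $[0,t]$, then for every $F\ge0$,
\[
\E_\rho\sum_\gamma F(\gamma)\le(1+\rho)e^{\rho t}\,\E\big[(1+\rho)^{J(X)}F(X)\big].
\]
Since $|\bar\gamma(s)|\le J(\gamma)+t$ for $s\le t$, the first two bounds follow from the choice $F=e^{J+t}$. For the last one, take $F=e^{\lambda u\cdot\bar\gamma(t)}$. The right-hand side becomes
\[
(1+\rho)\exp\big\{t\big(\rho+(1+\rho)\mu-1-\lambda u\cdot v\big)\big\},\qquad \mu=\sum_fp(f)e^{\lambda u\cdot f},
\]
and we use $\mu\le3$ and $\mu-1-\lambda u\cdot v\le\lambda^2$.
\end{proof}

In particular $I_t$ is finite. Moreover, $\Lambda_t$ and $|I_t|$ have moments of all orders that are polynomial in $t$ and $\rho$, because the particles of $I_t$ lie within distance $\Lambda_t$ of $vt$ at time $t$.

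\subsection{The Markov property}

Let $T$ be a deterministic time, or the first time at which $r_t$ reaches or crosses a given line, assumed finite. Let $\F_T$ be generated by the trajectories on $[0,T]$ of the particles of $I_T$. Let $W_T$ be the set of trajectories that share a site with an infected particle at some time in $[0,T]$.

\begin{lemma}\label{l:markov}
Given $\F_T$, the particles of $I_T$ continue as independent walks, and the other particles form an independent Poisson process with intensity $\rho Q$ restricted to $W_T^c$.
\end{lemma}

\begin{proof}
Let $I$ be a finite set of particles containing $w_0$, and compute $T(I)$ and $W(I)$ in the system made of $I$ alone. Then $I=I_T$ if and only if two conditions hold: all of $I$ is infected by time $T(I)$ in that system, and no other particle belongs to $W(I)$. The first condition and the set $W(I)$ depend only on the trajectories of $I$ up to time $T(I)$. Sum over $I$ with the Mecke formula. The claim follows because a Poisson process conditioned to have no point in $W(I)$ is a Poisson process on $W(I)^c$.
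\end{proof}

We may therefore \emph{complete} the healthy particles by adding an independent Poisson process on $W_T$, whose points we call \emph{fillers}. The result is a cloud $\omega'$ of density $\rho$, independent of $\F_T$ and of the future of $I_T$.

\section{Steering the infection}\label{s:steer}

\subsection{Tests}

Fix a cloud of density $\delta>0$ and a time horizon $n\ge3$. By Lemma~\ref{l:rw}(a), we can choose $C_0\ge1$ so that, for every $H\ge H(n):=C_0n/\varphi(n)$,
\begin{equation}\label{e:fresh}
\sum_{1\le j\le n/H}\ \sup_{t\ge jH}\ \sup_x\P[X_t=x]\le\frac12 .
\end{equation}

Suppose that we follow an infected particle, the \emph{carrier}, whose future is an independent walk given what has been revealed. A \emph{test} in direction $u$ at time $t$ is the following operation. We look for particles of the cloud that are at the carrier's site and did not pass through the space-time point of an earlier test. If there are any, we pick one and watch it and the carrier until time $t+H$. The one that is then further in direction $u$ becomes the carrier. If there are none, we keep the carrier until time $t+H$. We write $\sqrt H\zeta$ for the resulting change in the centered position of the carrier.

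\begin{lemma}\label{l:test}
There are $\theta\in(0,1)$ and $C$, depending only on $p(\cdot)$ and $\delta$, with the following property. If tests are made at times in $[0,n]$ at least $H\ge H(n)$ apart, with times and directions determined by the past, then each test satisfies
\[
\E[u\cdot\zeta\mid\text{past}]\ge2\theta,\qquad\E[e^{|\zeta|}\mid\text{past}]\le C .
\]
\end{lemma}

\begin{proof}
Given the past, the particles that avoided all earlier test points form a Poisson process. By~\eqref{e:fresh}, the trajectories that pass through the present test point and avoid the earlier ones have $Q$-mass at least $1/2$. So a new particle is found with probability at least $1-e^{-\delta/2}$, and its future is an independent walk. The maximum of two independent copies of $u\cdot\bar X_H$ has mean equal to half their expected distance. Now apply Lemma~\ref{l:rw}(b).
\end{proof}

Aiming the tests at a given particle shows that the infection spreads faster than diffusively.

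\begin{lemma}\label{l:fill}
Let $\rho_0>0$. There are $c,C>0$ such that the following holds for all $\rho\ge\rho_0$, $t\ge3$ and $|x|\le ct^{3/4}$. If an independent walk $w'$ started at $x$ is added to the system, then $w'$ is infected by time $t$ with probability at least $1-C\exp\{-t^{1/5}\}$.
\end{lemma}

\begin{proof}
By monotonicity we may take $\rho=\rho_0$, and we may assume that $t$ is large. Let $H=H(t)$ and $N=\lfloor t/2H\rfloor$. Start with the carrier $w_0$. Let $\sqrt HD_k$ be the position of the carrier relative to $w'$ at time $kH$. At that time, make a test in direction $u=-D_k/|D_k|$, or in any direction if $D_k=0$. If $\sqrt H\zeta'$ is the centered increment of $w'$ during the test, then
\[
|D_{k+1}|-|D_k|\le-u\cdot(\zeta-\zeta')+\frac{|\zeta-\zeta'|^2}{2|D_k|}.
\]
By Lemma~\ref{l:test}, the left-hand side has a bounded exponential moment, and its conditional mean is at most $-\theta$ when $|D_k|$ exceeds a constant $K$. So, for some $\lambda,c_1,C_1>0$, the variables $V_k=e^{\lambda|D_k|}$ satisfy
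\[
\E[V_{k+1}\mid\text{past}]\le(1-c_1)V_k\ \text{ if }|D_k|>K,\qquad\E[V_{k+1}\mid\text{past}]\le C_1\ \text{ if }|D_k|\le K .
\]
Thus $\E V_N\le(1-c_1)^NV_0+C$. In all dimensions $N\sqrt H$ is at least of order $t^{3/4}$, so $\E V_N\le C$ if the constant $c$ in the statement is small.

When $|D_k|\le K$, Lemma~\ref{l:rw}(a) shows that the carrier of time $kH$ meets $w'$ at time $(k+1)H$ with probability at least $q=cH^{-d/2}$. For $k\ge N$, let $A_k$ be the event that no such meeting occurs in $(NH,kH]$. Put $B=2C_1/q$ and $f_k=(V_k+B)\one_{A_k}$. On $A_k$, the conditional mean of $f_{k+1}$ is at most $C_1+(1-q)B\le(1-q/2)f_k$ if $|D_k|\le K$. Otherwise it is at most $f_k-c_1V_k\le(1-c_1/(1+B))f_k$. Hence
\[
\P[A_{2N}]\le\E f_{2N}\le Cq^{-1}e^{-cqN}.
\]
Finally, $qN\ge ct/H^{1+d/2}\ge ct^{1/4}$ in all dimensions.
\end{proof}

\subsection{Elementary bounds}

Fix $\rho_0>0$. We say that an event depending on $n$ holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability at most $C\exp\{-n^c\}$, uniformly in $u$ and in $\rho\in[\rho_0,n^{0.001}]$. The constants may depend on $p(\cdot)$ and $\rho_0$. The range of $\rho$ is allowed to grow with $n$ for the sake of Theorem~\ref{t:shape}(iii).

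Call a configuration \emph{typical at scale $n$} if the following hold for all $0\le s\le t\le2n$ and all particles $w,w'$ that visit the ball $\{|x|\le n^2\}$ by time $2n$. Here $\tau=\max\{t-s,n^{0.01}\}$.
\begin{enumerate}[(T1)]
\item $|\bar w(t)-\bar w(s)|\le\tau^{0.51}$, and $w$ jumps at most $10\tau$ times during $[s,t]$.
\item Every chain $\gamma$ with $|\gamma(s)|\le n^2$ satisfies $|\bar\gamma(t)-\bar\gamma(s)|\le C(1+\rho)\tau$.
\item If $t-s\ge n^{0.01}$ and $|w(s)-w'(s)|\le c(t-s)^{3/4}$, then $w$ infects $w'$ during $[s,t]$.
\item No site of the ball holds more than $n^{0.01}$ particles at time $t$. Every point of the ball is within distance $n^{0.005}$ of a particle at time $n$.
\end{enumerate}

\begin{lemma}\label{l:typical}
For suitable $c$ and $C$, the configuration is w.o.p.\ typical, under both $\PP_\rho$ and $\P_\rho$.
\end{lemma}

\begin{proof}
By~\eqref{e:palm} it suffices to treat $\PP_\rho$. Property (T1) follows from Lemma~\ref{l:rw}(c), Poisson tail bounds and a union bound, and (T4) follows from Poisson tail bounds. For integer times and a given starting site, (T2) follows from Lemma~\ref{l:first} and~\eqref{e:palm}. For integer times and two given sites, (T3) follows from Lemma~\ref{l:fill} and the Mecke formula. Only polynomially many times and sites are involved. To pass to real times in (T2), extend the chain backwards along its first particle to time $\lfloor s\rfloor$. In (T3), use (T1) and decrease $c$.
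\end{proof}

\section{Existence of the speed}\label{s:speed}

\begin{prop}\label{p:conc}
W.o.p., $|R_n-m_n|\le n^{0.94}$.
\end{prop}

\begin{proof}
We truncate all fronts to $[-n^2,n^2]$ without changing the notation. By Lemma~\ref{l:first} this affects $R_n$ and $m_n$ negligibly. Set
\[
\ell=(2n)^{0.51},\qquad r=n^{0.515},\qquad\Delta=n^{0.69},
\]
so that $(1+\rho)\ell=o(r)$ and $r=o(\Delta^{3/4})$. Write $B^a$ for the closed $a$-neighborhood of a set $B\subset\R^d$. We compare the martingale $V_t=\E_\rho[R_n\mid\F_t]$ with a deterministic function of the set $B_t=\{\bar w(t):w\in I_t\}$.

\emph{Step 1: the comparison function.} Let $B$ be a nonempty compact subset of $\{|x|\le n^{3/2}\}$ and let $s\le n$. In a cloud, let $S(B,s)$ be the largest of the numbers $u\cdot x$ for $x\in B$, and $u\cdot\bar\gamma(n)$ for chains $\gamma$ on $[s,n]$ with $\bar\gamma(s)\in B$. Put $\Phi(B,s)=\EE_\rho S(B,s)$. Then
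\begin{equation}\label{e:phi}
\Phi(B,s)\le\Phi(B',s')+C(1+\rho)\Delta\qquad\text{if }B^{\sqrt d}\subset B'\text{ and }|s-s'|\le2\Delta .
\end{equation}
To see this, translate the cloud by $s'-s$ in time, and in space by a lattice vector nearest to $v(s'-s)$. Centered positions change by at most $\sqrt d$. The final time changes by at most $2\Delta$, and the effect of this is bounded by (T2).

\emph{Step 2: two-sided bounds.} Fix $t\le n-\Delta$. Complete the healthy particles at time $t$ to a cloud $\omega'$, and compute $S$ in $\omega'$. We claim that, if both the true configuration and $\omega'$ are typical, then
\begin{equation}\label{e:sandwich}
S(B_t^{2r},t+\Delta)-3r\le R_n\le S(B_t^{2\ell},t).
\end{equation}

For the upper bound, take a chain that realizes $R_n$ and look at the last particle of $I_t$ that it uses. By (T1), the centered position of this particle stays in $B_t^\ell$. If the chain ends on it, we are done. Otherwise the next particle had centered position in $B_t^{2\ell}$ at time $t$, and from that particle on the chain uses only $\omega'$.

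For the lower bound, note that $R_n\ge\max_{x\in B_t}u\cdot x-\ell$. Each filler has met an infected particle by time $t$, so its centered position stays in $B_t^{2\ell}$. It remains to consider chains of $\omega'$ that start in $B_t^{2r}$ at time $t+\Delta$ and do not end on a filler. Let $w'$ be the particle that follows the last filler of such a chain, or its first particle if it uses no filler. At time $t$, the particle $w'$ was within distance $3r$ of an infected particle. By (T3) it is infected by time $t+\Delta$. The rest of the chain uses only true particles. This proves~\eqref{e:sandwich}.

By Lemma~\ref{l:typical} and Markov's inequality, w.o.p.\ the conditional probability given $\F_t$ that~\eqref{e:sandwich} fails is at most $n^{-3}$. Since $\omega'$ is independent of $\F_t$, w.o.p.
\begin{equation}\label{e:V}
\Phi(B_t^{2r},t+\Delta)-3r-1\le V_t\le\Phi(B_t^{2\ell},t)+1 .
\end{equation}

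\emph{Step 3: increments.} Let $t,t'\le n-\Delta$ with $|t-t'|=\ell$. By (T2), w.o.p.\ the sets $B_t$ and $B_{t'}$ are at Hausdorff distance at most $r$. Then~\eqref{e:phi} and~\eqref{e:V} give
\[
V_t\le\Phi(B_t^{2\ell},t)+1\le\Phi(B_{t'}^{2r},t'+\Delta)+C(1+\rho)\Delta\le V_{t'}+C(1+\rho)\Delta .
\]
The roles of $t$ and $t'$ can be exchanged, so w.o.p.\ $|V_t-V_{t'}|\le b:=Cn^{0.691}$. Since $B_0=\{0\}$, the same inequalities place $V_0$ w.o.p.\ within $b$ of a deterministic number.

Let $N\ell$ be the last multiple of $\ell$ below $n-\Delta$, so that $N\le n^{0.49}$. By (T2), w.o.p.\ $|R_n-R_{N\ell}|\le b/3$. As $R_{N\ell}$ is $\F_{N\ell}$-measurable, w.o.p.\ $|R_n-V_{N\ell}|\le b$.

Replace each increment of $(V_{k\ell})_{k\le N}$ by zero when its modulus exceeds $b$, and subtract its conditional mean. The increments are bounded by $2n^2$, so this changes their sum by a quantity whose $L^1$ norm is at most $C\exp\{-n^c\}$. Azuma's inequality for the new martingale shows that w.o.p.\ $|V_{N\ell}-V_0|\le n^{0.939}$. Thus $R_n$ is w.o.p.\ within $2n^{0.939}$ of a deterministic number, and the proposition follows.
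\end{proof}

\begin{prop}\label{p:speed}
The limit $\sigma_\rho(u)=\lim_nm_n/n$ exists. For large $n$, uniformly in $u$ and in $\rho\in[\rho_0,n^{0.001}]$, we have $|m_n-\sigma_\rho(u)n|\le n^{0.95}$. Moreover, w.o.p.\ $|R_n-\sigma_\rho(u)n|\le n^{0.95}$.
\end{prop}

\begin{proof}
Let $k$ be large, $\rho\le k^{0.001}$ and $k^2\le n\le k^4$. Apply Proposition~\ref{p:conc} at scale $k$, together with~\eqref{e:palm}, at each time $jk\le n$ and each site with $|x|\le n^2$. W.o.p., whenever such a site is occupied at such a time, the infection restarted from it advances in direction $u$, in centered position, by $m_k\pm k^{0.94}$ in time $k$. The set $I_{(j+1)k}$ is the union of the infections restarted from the sites that are infected at time $jk$. So $|R_{(j+1)k}-R_{jk}-m_k|\le k^{0.94}$ for all these $j$.

Sum over $j$, use (T2) for the remaining time, and take expectations with the help of Lemma~\ref{l:first}. This gives
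\[
|m_n/n-m_k/k|\le3k^{-0.06}.
\]
Any $n\ge k^2$ lies in $[\tilde k^2,\tilde k^4]$ for some $\tilde k$ in the sequence $k,k^2,k^4,\dots$. Iterating, we get $|m_n/n-m_k/k|\le4k^{-0.06}$ for all $n\ge k^2$. Hence the limit exists and $|m_k-\sigma_\rho(u)k|\le4k^{0.94}$. The last claim follows from Proposition~\ref{p:conc}.
\end{proof}

\section{Dependence on the density}\label{s:density}

\subsection{A differential inequality}

For a trajectory $w$, let $D_wR_n\ge0$ be the increase in $R_n$ caused by adding $w$ to the system.

\begin{prop}\label{p:diff}
Let $0<\rho_0<\rho_1$. There is $c>0$ such that, for all large $n$, all $u$ and all $\rho\in[\rho_0,\rho_1]$,
\[
\int\E_\rho[D_wR_n]\,Q(dw)\ge cn^{0.98}.
\]
\end{prop}

\begin{proof}
Choose a lattice unit vector $f$ with $u\cdot f\ge d^{-1/2}$. For an additional trajectory $w$, let $\tau(w)$ be the first time it shares a site with an infected particle. Let $G_t(w)$ be the increase in $R_n$ caused by adding $w$ at time $t$ as an infected particle. It depends on $w$ only through its path on $[t,n]$, and
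\begin{equation}\label{e:GD}
G_t(w)\le D_wR_n\qquad\text{if }t\ge\tau(w).
\end{equation}

\emph{Step 1: translating the state.} Fix $t<n$ and condition on $\F_t$. By Lemma~\ref{l:markov}, the numbers of healthy particles on the sites $x$ are independent Poisson variables with means $\rho h(x)$, where
\[
1-h(x)=Q[w(t)=x,\ \tau(w)\le t].
\]
Let $g(x)$ be the conditional mean of $G_t(w)$ when $w$ is an independent walk started at $x$ at time $t$.

Consider the translated system, which at time $t$ has $\xi_t(x-f)$ infected particles and a Poisson number of healthy ones, of mean $\rho h(x-f)$, at each $x$. Its expected front at time $n$ is $\E_\rho[R_n\mid\F_t]+u\cdot f$. Since $h\le1$, it can be realized as a subsystem of the original system enlarged by \emph{extra} particles. Namely, at each $x$ we add $\xi_t(x-f)$ particles, and a Poisson number of particles of mean $\rho(1-h(x))$.

Declare all the extra particles infected at time $t$. A chain in the enlarged system can then be started from the last extra particle that it uses, if there is one. So the front of the enlarged system is at most $R_n+\sum_{w\text{ extra}}G_t(w)$. Taking conditional expectations gives
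\begin{equation}\label{e:shift}
u\cdot f\le\sum_x\big[\rho(1-h(x))+\xi_t(x-f)\big]g(x).
\end{equation}

Now take expectations and integrate over $t\in[0,n]$. By the properties of $Q$ listed in Section~\ref{s:basic},
\begin{equation}\label{e:psi}
d^{-1/2}n\le\int\E_\rho[\Psi(w)]\,Q(dw),
\end{equation}
where
\[
\Psi(w)=\rho\int_0^n\one_{\{\tau(w)\le t\}}G_t(w)\,dt+\frac1{p(f)}\sum_t\xi_t(w(t-))\,G_t(w),
\]
and the sum is over the times $t\le n$ at which $w$ jumps by $f$. Almost surely, only times $t\ge\tau(w)$ contribute to this sum.

\emph{Step 2: a particle is useful only briefly.} Suppose that the configuration without $w$ is typical and that $w$ satisfies (T1). We claim that $G_t(w)=0$ for $\tau+n^{0.01}\le t\le n$, where $\tau=\tau(w)$. Let $y$ be an infected particle that $w$ meets at time $\tau$.

A particle that meets $w$ at a time $s\in[t,n]$ was within distance $2(s-\tau)^{0.51}$ of $y$ at time $\tau$. By (T3), it is infected by time $s$ without the help of $w$. So $w$ infects no new particle after time $t$.

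Also, by (T4), some particle is within distance $n^{0.005}$ of $w(n)+2n^{0.005}u$ at time $n$. It was within distance $5(n-\tau)^{0.51}$ of $y$ at time $\tau$, so it is infected by time $n$. Hence $u\cdot\bar w(n)\le R_n$, and the claim follows.

By the claim, \eqref{e:GD}, (T1) and (T4), in this case $\Psi(w)\le Cn^{0.02}D_wR_n$.

\emph{Step 3: the atypical part.} Since $\Psi(w)=0$ unless $\tau(w)\le n$, the Mecke formula writes the remaining part of the integral in~\eqref{e:psi} as $\rho^{-1}$ times the expectation of a sum over $w\in I_n$. This sum is at most
\[
C\Lambda_n|I_n|\sum_{w\in I_n}(n+J(w)),
\]
where $J(w)$ is the number of jumps of $w$ by time $n$. By Lemma~\ref{l:first}, its second moment is polynomial in $n$.

The sum vanishes unless some $w\in I_n$ violates (T1) or leaves an atypical configuration when removed. By Lemmas~\ref{l:first} and~\ref{l:typical} and the Mecke formula, this has probability at most $C\exp\{-n^c\}$. By the Cauchy--Schwarz inequality, the atypical part tends to zero. The proposition now follows from~\eqref{e:psi}.
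\end{proof}

\subsection{Properties of the speed}

\begin{prop}\label{p:sigma}
For each $u$, the function $\rho\mapsto\sigma_\rho(u)$ is continuous. If $\rho<\rho'$, then
\[
\inf_u\big(\sigma_{\rho'}(u)-\sigma_\rho(u)\big)>0 .
\]
Moreover, $\inf_u\sigma_\rho(u)>0$ and $\sup_u\sigma_\rho(u)\le5\max\{\sqrt\rho,\rho\}$ for all $\rho$, and $\inf_u\sigma_\rho(u)\ge c\rho$ for large $\rho$.
\end{prop}

\begin{proof}
Couple all densities by giving the particles labels in $(0,\infty)$, the cloud of density $\rho$ being formed by the labels up to $\rho$. Then $R_n$ is nondecreasing in $\rho$. It is almost surely constant near any given $\rho$, because only finitely many particles are infected by time $n$ at density $\rho+1$. So $m_n$ is continuous in $\rho$. The convergence in Proposition~\ref{p:speed} is locally uniform in $\rho$, hence $\sigma_\rho(u)$ is continuous too.

The increase of $R_n$ between the densities $\rho$ and $\rho'$ is at least the sum of its jumps. By the Mecke formula and Proposition~\ref{p:diff},
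\[
m_n(\rho',u)-m_n(\rho,u)\ge\int_\rho^{\rho'}\!\!\int\E_a[D_wR_n]\,Q(dw)\,da\ge c(\rho'-\rho)n^{0.98}.
\]
Proposition~\ref{p:speed} then gives
\[
\sigma_{\rho'}(u)-\sigma_\rho(u)\ge c(\rho'-\rho)n^{-0.02}-2n^{-0.05},
\]
which is positive for large $n$. Since $\sigma_{\rho/2}\ge0$, we also get $\inf_u\sigma_\rho(u)>0$.

By Jensen's inequality and Lemma~\ref{l:first}, $\sigma_\rho(u)\le\lambda+4\rho/\lambda$ for every $\lambda\in(0,1]$. The choice $\lambda=\min\{1,\sqrt\rho\}$ gives the upper bound.

Finally, let $\rho$ be large, let $n=\rho^{1000}$, and take a lattice unit vector $f$ with $u\cdot f\ge d^{-1/2}$. The number of particles that stay at a given site during a given unit time interval is Poisson with mean $\rho/e$. So, with probability tending to one as $\rho\to\infty$, each site $jf$ with $0\le j\le\rho n$ holds at least $\rho/4$ particles throughout $[0,n]$.

Put a marker at the origin, and move it by $f$ whenever a particle jumps by $f$ from the marked site. While the marker is on these sites and the occupation bound holds, it jumps at rate at least $p(f)\rho/4$, and all the sites it has visited remain infected. Hence $R_n\ge(c\rho-1)n$ with probability tending to one. Proposition~\ref{p:speed} applies to this $n$ and gives $\sigma_\rho(u)\ge c\rho-2$.
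\end{proof}

\section{The limit shape: proof of Theorems~\ref{t:speed} and~\ref{t:shape}}\label{s:shape}

Extend $\sigma_\rho$ to $\R^d$ by positive homogeneity. As a limit of averages of support functions, it is convex. It is therefore the support function of the compact convex set
\[
L_\rho=\{x:u\cdot x\le\sigma_\rho(u)\text{ for all }u\}.
\]

\begin{proof}[Proof of Theorem~\ref{t:shape}]
Proposition~\ref{p:sigma} shows that the origin is an interior point of $L_\rho$. It also gives (ii) and (iii), since pointwise convergence of support functions implies Hausdorff convergence. For (i), fix $\rho$. It suffices to show that w.o.p.\ both assertions hold for all $t\in[n,n+1]$, and then to sum over $n$. We assume that the configuration is typical at scale $n$.

Apply Proposition~\ref{p:speed} to a $1/n$-net of directions. By (T2), w.o.p.\ $R_t(u)\le\sigma_\rho(u)t+2n^{0.95}$ for all $u$ and all $t\in[n,n+1]$. Since $\inf_u\sigma_\rho(u)>0$, the first assertion follows.

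For the second, let $k=\sqrt n$. Apply Proposition~\ref{p:speed} at scale $k$ in the same way, at all times $jk\le n$ and all sites with $|x|\le n^2$. W.o.p., from each of these points that is occupied, and for each $u$, there is a chain of duration $k$ whose centered displacement $z$ satisfies
\begin{equation}\label{e:step}
u\cdot z\ge\sigma_\rho(u)k-2k^{0.95},\qquad|z|\le Ck .
\end{equation}
Let $w$ be a particle with $y:=\bar w(t)\in(t-t^{0.98})L_\rho$, for some $t\in[n,n+1]$. Let $N=\lceil(n-n^{0.98}/2)/k\rceil$, so that $y/N\in kL_\rho$. Starting from $w_0$, we concatenate chains as in~\eqref{e:step}, and we call $Y_j$ the centered position after $j$ of them.

For $j<N$, choose $u$ in the direction of $d_j=jy/N-Y_j$. Since $u\cdot y/N\le\sigma_\rho(u)k$,
\[
|d_{j+1}|^2\le|d_j|^2+4k^{0.95}|d_j|+Ck^2 .
\]
Summing over $j$ gives $\max_{j\le N}|d_j|\le C(Nk^{0.95}+k\sqrt N)\le Cn^{0.975}$.

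For $j\ge N$, choose $u$ in the direction of $d_j=y-Y_j$. Now
\[
|d_{j+1}|^2\le|d_j|^2-ck|d_j|+Ck^2,
\]
so $|d_j|$ decreases by at least $ck/4$ at each step until it is at most $C'k$, for some constant $C'$. This takes time at most $Cn^{0.975}$. Thus, at some time before $n-n^{0.98}/4$, an infected particle has centered position within $C'\sqrt n$ of $y$. By (T1) and (T3), it infects $w$ by time $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:speed}]
Put $s(\rho)=v_1+\sigma_\rho(e_1)$. Proposition~\ref{p:speed}, (T2) and the Borel--Cantelli lemma give $r_t/t\to s(\rho)$ almost surely. The properties of $s$ follow from Proposition~\ref{p:sigma}.
\end{proof}

\section{Large deviations: proof of Theorem~\ref{t:ld}}\label{s:ld}

We fix $\rho$ and $u$ and write $\sigma=\sigma_\rho(u)$. The two upper bounds in Theorem~\ref{t:ld} are the case $u=e_1$ of Propositions~\ref{p:up} and~\ref{p:down} below.

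The lower bounds involve only $w_0$. First, $\P_\rho[w_0(t)\cdot e_1\ge a't]\ge e^{-Ct}$. Second, given $w_0$, the probability that it meets no particle by time $t$ is $e^{-\rho q}$, where $q$ is the $Q$-mass of the trajectories that meet it. The mean of $q$ is the expected number of sites visited by the difference of two independent walks. This is at most $C\varphi(t)$ by Lemma~\ref{l:rw}(d). So, with probability at least $1/2$, both $q\le4C\varphi(t)$ and $w_0(t)\cdot e_1\le at$. Hence $\P_\rho[r_t\le at]\ge\frac12e^{-4C\rho\varphi(t)}$.

\subsection{Speed-up}

\begin{prop}\label{p:up}
If $a>\sigma$, there is $c>0$ such that $\P_\rho[R_t\ge at]\le e^{-ct}$ for all large $t$.
\end{prop}

\begin{proof}
Each particle of $I_{t+k}$ is reached by a chain that starts on a particle of $I_t$ and afterwards uses only particles that are healthy at time $t$. Completing the healthy particles to a cloud, we obtain from Lemma~\ref{l:markov} that
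\[
Z_{t+k}(\lambda)\le Z_t(\lambda)Z_k(\lambda).
\]

Let $\gamma\in(0,1)$ be such that $R_k\le\sigma k+k^{0.95}$ except with probability $Ce^{-k^\gamma}$. Take $k$ large, $\lambda=k^{\gamma/2-1}$ and $A=10(1+\rho)$. By Lemma~\ref{l:first}, the particles with $|\bar w(k)|>Ak$ contribute at most one to $Z_k(\lambda)$. The number of the other particles has second moment at most $Ck^{2d}$. Therefore
\[
Z_k(\lambda)\le1+Ck^d\big(e^{\lambda(\sigma k+k^{0.95})}+e^{\lambda Ak-k^\gamma/2}\big)\le e^{\lambda k(\sigma+a)/2}
\]
if $k$ is large enough. For this fixed $k$,
\[
\P_\rho[R_t\ge at]\le e^{-\lambda at}Z_t(\lambda)\le Ce^{-\lambda t(a-\sigma)/2}.\qedhere
\]
\end{proof}

\subsection{Slowdown}

\begin{prop}\label{p:down}
If $0<a<\sigma$, there is $c>0$ such that $\P_\rho[R_n\le an]\le e^{-c\varphi(n)}$ for all large $n$.
\end{prop}

\begin{proof}
By continuity, choose $\rho'<\rho$, $\sigma'$ and $\varepsilon>0$ such that
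\[
0<\sigma'<\sigma_{\rho'}(u)\qquad\text{and}\qquad\sigma'(1-3\varepsilon)-\varepsilon>a .
\]
Split the cloud into independent \emph{fast} and \emph{slow} clouds, of densities $\rho'$ and $\delta=\rho-\rho'$. Let $\theta$ be given by Lemma~\ref{l:test} for the density $\delta$.

By Lemma~\ref{l:typical} and Proposition~\ref{p:speed}, there are $A\ge\sigma'$ and $\gamma\in(0,1/5]$ such that the following holds at density $\rho'$, except with probability $Ce^{-M^\gamma}$. Some chain of duration $M$ from the origin has centered displacement $z$ satisfying
\begin{equation}\label{e:fast}
u\cdot z\ge\sigma'M,\qquad|z|\le AM,
\end{equation}
and it uses only particles that start within distance $AM$ of the origin.

Let $M_0$ be a large constant, and let $M$ be the least integer with $M\ge M_0$ and $M^{2-2\gamma}\ge H(n)$. Put
\[
H=M^{2-2\gamma},\qquad b=M/\sqrt H=M^\gamma,\qquad\eta=\theta/\sqrt H .
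\]
Then $M\le H\le Cn/\varphi(n)$ and $M^3=o(n)$. Taking $M_0$ large ensures that $\eta\le\sigma'$. The constants in Steps 2 and 3 below do not depend on $M$.

\emph{Step 1: the construction.} We pass the infection from carrier to carrier, starting with $w_0$. When the carrier is at $x$ at time $t$, let
\[
U=u\cdot(x-vt)-\eta t .
\]
The construction proceeds in cycles. Each cycle consists of a run followed by an escape.

A \emph{run} may use its first carrier and the fast particles that were not examined in earlier runs. It consists of at most $M^2$ steps, each of duration $M$. At the beginning of a step we \emph{examine} all the particles of the run that are within distance $AM$ of the carrier. The step succeeds if these particles contain a chain from the carrier that satisfies~\eqref{e:fast}. The last particle of such a chain then becomes the carrier. If the step fails, we keep the carrier during this step and the run ends. The run is \emph{complete} if all $M^2$ steps succeed.

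An \emph{escape} is a sequence of tests in direction $u$, of duration $H$ each, made with the slow cloud. It ends as soon as $U$ is at least $3AM$ above its value at the beginning of the last step of the run. Tests after time $n$ are made with an artificial new particle, so that the bounds of Lemma~\ref{l:test} always hold. This affects nothing before time $n$.

We never reveal a trajectory beyond the current time. So, at the beginning of every step or test, the future of the carrier is an independent walk. Let $\tau_i$ be the duration of the $i$-th run and $\kappa_i$ the number of tests in the $i$-th escape. Below, $\P_i$ and $\E_i$ refer to the conditional law given the past at the beginning of cycle $i$.

\emph{Step 2: runs are rarely incomplete.} We show that
\begin{equation}\label{e:run}
\P_i[\text{run $i$ is not complete}]\le e^{-c_1b}.
\end{equation}
The unexamined fast particles form a Poisson process on the trajectories that avoid the previously examined balls. Complete them to a cloud by adding fillers, each of which passes through one of these balls.

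Successful steps do not decrease $U$. So $U$ is larger by at least $3AM$ at the beginning of any step of this run than at the beginning of any step of an earlier run. Suppose that a filler $w$ is within distance $AM$ of the carrier at the beginning $t$ of a step of this run. Then, for some $s\le t$,
\begin{equation}\label{e:irregular}
u\cdot(\bar w(t)-\bar w(s))\ge AM+\eta(t-s).
\end{equation}
By Lemma~\ref{l:rw}(c), the trajectories that pass through a given site at time $t$ and satisfy~\eqref{e:irregular} have $Q$-mass at most $e^{-\eta AM}=e^{-\theta Ab}$.

There are only polynomially many, in $M$, space-time points at which a step of the run could begin. Consider the completed cloud together with the first carrier, and take a union bound using~\eqref{e:palm}. Except with probability $CM^Ce^{-cb}$, two things hold at all of these points. No particle of the completed cloud within distance $AM$ satisfies~\eqref{e:irregular}. And if the point is occupied, a chain satisfying~\eqref{e:fast} starts from it and uses only particles that are initially within distance $AM$.

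On this event the chains needed by the run use no filler, so the run is complete. This proves~\eqref{e:run} when $M_0$ is large.

\emph{Step 3: escapes are short.} Let $Y$ be the centered displacement of the carrier during the failed step, and let $Y=0$ if no step fails. Summing over the steps and using $M\le H$, we get $\E_ie^{|Y|/\sqrt H}\le CM^2$.

The escape has to increase $U/\sqrt H$ by at most $y=(3A+1)b+|Y|/\sqrt H$, and each test increases it by $u\cdot\zeta-\theta$. By Lemma~\ref{l:test}, there are $\lambda_0\in(0,1]$ and $\lambda_1>0$ such that
\[
\E[e^{-\lambda_0(u\cdot\zeta-\theta)}\mid\text{past}]\le e^{-\lambda_1}.
\]
So, given the run, $\kappa_i>k$ has probability at most $e^{y-\lambda_1k}$. It follows that $\E_ie^{\lambda_1\kappa_i/2}\le e^{C_1b}$ for some constant $C_1$.

Let $\beta=\min\{1,c_1/(2C_1)\}$ and $\lambda=\beta\lambda_1/4$. By Jensen's inequality, $\E_ie^{2\lambda\kappa_i}\le e^{c_1b/2}$. We split according to whether the run is complete, and use~\eqref{e:run} and the Cauchy--Schwarz inequality. Since $M^3/H\ge M$, for large $M_0$ this gives
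\begin{equation}\label{e:super}
\E_i\exp\{\lambda(\kappa_i-\varepsilon\tau_i/H)\}\le e^{-c_1b/4}+e^{c_1b/4-\lambda\varepsilon M^3/H}\le1 .
\end{equation}

\emph{Step 4: conclusion.} By~\eqref{e:super} and the maximal inequality for nonnegative supermartingales, except with probability $e^{-\lambda\varepsilon n/H}\le e^{-c\varphi(n)}$,
\[
H\sum_{i\le j}\kappa_i\le\varepsilon\sum_{i\le j}\tau_i+\varepsilon n\qquad\text{for all }j .
\]
Let $j$ be the number of cycles finished by time $n$. Applying this bound to $j+1$, we find
\[
\sum_{i\le j}\tau_i\ge(1-2\varepsilon)n-M^3\ge(1-3\varepsilon)n .
\]
During cycle $i$, the centered position of the carrier advances in direction $u$ by at least $\sigma'(\tau_i-M)+3AM\ge\sigma'\tau_i$.

After cycle $j$ we follow the carrier until time $n$. By Lemma~\ref{l:rw}(c) and a union bound over the possible values of $j\le n$, it loses more than $\varepsilon n$ with probability at most $(n+1)Ce^{-cn}$. Outside the two exceptional events, $R_n\ge\sigma'(1-3\varepsilon)n-\varepsilon n>an$.
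\end{proof}

\section{Local survival: proof of Theorem~\ref{t:local}}\label{s:local}

Theorem~\ref{t:shape}(iii) gives $0<\rho_{\loc}<\infty$. If $\rho<\rho_{\loc}$, then $-v\notin L_\rho$, and Theorem~\ref{t:shape}(i) shows that the infection dies out locally. If $\rho>\rho_{\loc}$, then $-v$ is an interior point of $L_\rho$ by Theorem~\ref{t:shape}(ii). So every site is eventually free of healthy particles. Since the cloud is mixing in time, every site is occupied at arbitrarily large times, and the infection survives locally.

It remains to treat $d=1$ and $\rho=\rho_{\loc}$. By symmetry we assume $v<0$, so that $s(\rho)=0$. Chains cannot cross without meeting, which has two consequences. All particles between $w_0(t)$ and $r_t$ are infected. And $r_t$ does not change if all the particles in $(-\infty,0]$ are infected at time zero.

\begin{prop}\label{p:critical}
If $d=1$, $v<0$ and $s(\rho)=0$, then $\P_\rho[r_t\to-\infty]=0$.
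\end{prop}

\begin{proof}
In a cloud, let $\hat r_t$ be the right front of the infection started from all the particles in $(-\infty,0]$. Every particle in $(-\infty,\hat r_t]$ is infected at time $t$. The same front is obtained by starting from the rightmost occupied site of $(-\infty,0]$, so $\hat r_t/t\to0$ almost surely. By~\eqref{e:palm}, it suffices to show that $\pi=\PP_\rho[\hat r_t\to-\infty]$ vanishes.

Suppose that $\pi>0$, and put $\alpha=|v|/2$. For every large integer $J$ we can choose $M$, and then $K$, so that with probability at least $\pi/4$,
\begin{equation}\label{e:trap}
\begin{gathered}
\hat r_t+\alpha t\ge-J\ \text{ for all }t,\qquad\hat r_t+\alpha t\le K\ \text{ for }t\le M,\\
\hat r_t\le-2J-1\ \text{ for }t\ge M .
\end{gathered}
\end{equation}
We say that a space-time point is a \emph{trap} for a cloud if~\eqref{e:trap} holds for the cloud seen from that point.

Let $U_t=r_t+\alpha t$, and for $j\ge1$ let $T_j=\inf\{t:U_t\ge j\}$. Then $U_t\le j+1$ for $t\le T_j$, and $T_j/j\to1/\alpha$ almost surely. Call $j$ \emph{tame} if
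\[
w(t)+\alpha t<j+J\qquad\text{for all }w\in I_{T_j}\text{ and }t\ge T_j .
\]

\emph{Many indices are tame.} For a particle $w$ infected at time $\tau$, let
\[
O(w)=\sup_{t\ge\tau}\{w(t)-w(\tau)+\alpha(t-\tau)\},
\]
and let $j_0$ be the first index with $T_{j_0}\ge\tau$. We have $w(\tau)+\alpha\tau\le j_0+1$. So $w$ can violate the condition for $j$ only if $j_0\le j\le j_0+1+O(w)-J$.

By Lemma~\ref{l:rw}(c), the increments of $w$ after $\tau$ give $O(w)\ge a$ with probability at most $e^{-\alpha a}$. By the Mecke formula and the strong Markov property of $w$ at time $\tau$, the expected number of non-tame indices with $T_j\le2N/\alpha$ is therefore at most
\[
Ce^{-\alpha J}\,\E_\rho|I_{2N/\alpha}|\le Ce^{-\alpha J}N .
\]
Fix $J$ large. Then, for large $N$, the expected number of tame indices $j\le N$ is at least $N/2$.

\emph{Tame indices push the front back.} Complete the healthy particles at time $T_j$ to a cloud $\omega'$. Call $j$ a \emph{drop} if it is tame and $(r_{T_j}+2J,T_j)$ is a trap for $\omega'$. By Lemma~\ref{l:markov}, the number $D_N$ of drops $j\le N$ satisfies
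\begin{equation}\label{e:drops}
\E D_N\ge\pi N/8\qquad\text{for large }N .
\end{equation}

Let $j$ be a drop, and consider the auxiliary infection in $\omega'$ started from $(-\infty,r_{T_j}+2J]$ at time $T_j$. By tameness and the first condition in~\eqref{e:trap}, the particles of $I_{T_j}$ stay to the left of its front. So every particle of $\omega'$ that they meet already carries the auxiliary infection, and $r_t$ never exceeds the auxiliary front.

The other two conditions in~\eqref{e:trap} now give $U_t\le j+1+2J+K$ on $[T_j,T_j+M]$, and $r_t\le r_{T_j}-1$ after time $T_j+M$. With $K'=\lceil2J+K+2\rceil$, it follows that
\[
r_{T_i}\le r_{T_j}-1\qquad\text{for all }i\ge j+K' .
\]
Selecting drops that are $K'$ apart, we get $D_N\le K'(1+2\sup_{t\le T_N}|r_t|)$. This is almost surely $o(N)$, because $r_t/t\to0$. Since $D_N\le N$, bounded convergence contradicts~\eqref{e:drops}.
\end{proof}

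By Proposition~\ref{p:critical}, almost surely there is an integer $m$ such that $r_t\ge-m$ at arbitrarily large times. Fix $x\in\Z$. Whenever $r_t\ge-m$, a particle at the front reaches $[x,\infty)$ within one unit of time with conditional probability at least $c(m,x)>0$. By the conditional Borel--Cantelli lemma, $\limsup_tr_t=+\infty$ almost surely.

The front moves by steps of size one. So either $r_t=x$ at arbitrarily large times, or eventually $w_0(t)<x<r_t$. In the second case every particle that visits $x$ at a late time is infected. In both cases $x$ holds infected particles at arbitrarily large times. This proves Theorem~\ref{t:local}.\qed

\appendix

\section{Random walk estimates}

\begin{lemma}\label{l:rw}
Let $X'$ be an independent copy of $X$, and let $t\ge1$. The following bounds hold uniformly in the unit vector $u$.
\begin{enumerate}[(a)]
\item $\P[X_t=x]\le Ct^{-d/2}$ for all $x$, and $\P[X_t-X'_t=x]\ge c_Kt^{-d/2}$ for $|x|\le K\sqrt t$.
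\item $\E|u\cdot(X_t-X'_t)|\ge c\sqrt t$ and $\E\exp\{|\bar X_t|/\sqrt t\}\le C$.
\item For $a>0$ and $\eta\in(0,1]$,
\[
\P[u\cdot\bar X_s\ge a+\eta s\text{ for some }s\ge0]\le e^{-\eta a},\qquad\P\Big[\sup_{s\le t}|\bar X_s|\ge a\Big]\le Ce^{-c\min\{a,a^2/t\}}.
\]
\item For $t\ge3$, the expected number of sites visited by $X-X'$ by time $t$ is at most $C\varphi(t)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The coordinates of $X$ are independent differences of Poisson processes, so (a) follows from the local central limit theorem; see~\cite[Chapter~2]{ll}. The first bound in (b) holds because the second moment is at least $ct$ and the fourth moment is at most $Ct^2$. The second bound follows from the moment generating function of the coordinates. For (c), apply optional stopping to the supermartingales $\exp\{\lambda u\cdot\bar X_s-\lambda^2s\}$, $\lambda\in[0,1]$.

For (d), a site visited by time $t$ is occupied during the next $t$ units of time for an expected duration $\int_0^t\P[X_s=X'_s]\,ds$. By (a), this is at least $ct/\varphi(t)$. The total time available is $2t$, which gives the bound.
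\end{proof}

\end{document}
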